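\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\qedsymbol}{$\diamond$}
\newcommand{\heading}[1]{\bigskip\noindent{\bf #1 }}
\newcommand{\R}{\mathbf{R}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\CH}{\mathbf{CH}}
\newcommand{\Gr}{\mathcal{G}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\f}[1]{\mathfrak{#1}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Hess}{Hess}

\title{Totally geodesic submanifolds and arithmetic manifolds}
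\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $M$ be a closed, connected $n$-manifold, $n\geq 3$, with a $C^\infty$ Riemannian metric of negative sectional curvature. Farb and Weinberger \cite{FW1,FW2} showed how to recognize that $M$ is an arithmetic locally symmetric manifold from its {\em hidden symmetries}, the isometries of finite covers that do not come from $M$. If there are infinitely many of these, then $M$ is arithmetic.

A hidden symmetry leaves a trace in $M$, since its fixed set projects to a union of closed, totally geodesic submanifolds. In this paper we ask whether such submanifolds already detect the arithmetic metric, when no isometry is given.

\begin{definition}[Maximal submanifold]
A {\em subspace} of $\widetilde M$ is a complete, connected, totally geodesic submanifold. A {\em closed totally geodesic submanifold} of $M$ is the immersed quotient $\Stab(P)\backslash P$ of a subspace $P$ whose stabilizer in $\pi_1(M)$ acts on it cocompactly. One of these is {\em contained} in another if this is so for some choice of lifts. It is {\em maximal} if it is proper and is contained in no other proper one.
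\end{definition}

Suppose first that $M$ is known to be locally symmetric. Then $M$ is arithmetic as soon as it has infinitely many maximal closed totally geodesic submanifolds of dimension at least $2$. For real and complex hyperbolic manifolds this is due to Bader, Fisher, Miller and Stover \cite{BFMS1,BFMS2}; see also \cite{MM,BU}. In the other two rank one geometries every lattice is arithmetic \cite{Co,GS}.

In variable curvature, Filip, Fisher and Lowe \cite{FFL} proved that if the metric is {\em real analytic} and $M$ has infinitely many closed totally geodesic {\em hypersurfaces}, then $M$ is an arithmetic hyperbolic manifold. They conjectured that local symmetry and arithmeticity should follow for smooth metrics, and for maximal submanifolds of any dimension at least $2$. Our main result proves this above the middle dimension.

\begin{theorem}[Detecting the arithmetic metric]
\label{theorem:main}
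Let $M$ be a closed, negatively curved, smooth Riemannian $n$-manifold. If $M$ has infinitely many maximal closed totally geodesic submanifolds of dimension greater than $n/2$, then $M$ is locally symmetric and arithmetic.

In particular, if $n\geq3$ and $M$ has infinitely many closed totally geodesic hypersurfaces, then $M$ is homothetic to an arithmetic real hyperbolic manifold.
\end{theorem}

Some condition on the dimension is needed, because the general conjecture is false.

\begin{theorem}[Failure in high codimension]
\label{theorem:example}
For every even $n\geq12$ there is a closed $n$-manifold with a smooth, negatively curved metric which is not locally symmetric, and which has infinitely many maximal closed totally geodesic submanifolds of dimension at least $2$.
\end{theorem}

\heading{Remarks.}
\begin{enumerate}
\item Theorem \ref{theorem:main} assumes nothing about pinching or about $\pi_1(M)$. Its conclusion includes complex and quaternionic hyperbolic manifolds, which have no totally geodesic hypersurfaces.

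\item By induction on $n$, Theorem \ref{theorem:main} describes the closed totally geodesic submanifolds of dimension greater than $n/2$ in any $M$. With finitely many exceptions, they lie in finitely many closed totally geodesic submanifolds that are locally symmetric and arithmetic.

\item The manifolds in Theorem \ref{theorem:example} are diffeomorphic to arithmetic complex hyperbolic manifolds. By \cite{FW1}, hidden symmetries single out the arithmetic metric on such a manifold. Having infinitely many maximal totally geodesic submanifolds does not.

\item We do not know the best bound that could replace $n/2$, nor whether Theorem \ref{theorem:example} holds for analytic metrics.
\end{enumerate}

\heading{Invariant measures.}
Fix $2\leq k<n$. Let $\Gr$ be the bundle of $k$-planes in $TM$, and let $Z\subset\Gr$ be the closed set of planes that lift to tangent planes of $k$-dimensional subspaces. The planes coming from a single subspace form a {\em leaf} of $Z$. For an analytic metric $Z$ is an analytic set, and this is the starting point of \cite{FFL}. For a smooth metric $Z$ could a priori be transversally a Cantor set, so we study the measures that it carries.

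Each $u\in\R^k$ defines a flow $B_u$ on orthonormal $k$-frames $e:\R^k\to T_xM$, by parallel transport along the geodesic with velocity $e(u)$. Call a probability measure on $Z$ {\em invariant} if its $O(k)$-invariant lift is preserved by every $B_u$. For example, the normalized volume of a closed totally geodesic $k$-manifold $N$ gives an invariant measure $\mu_N$. The invariant measures form a compact convex set, whose extreme points we call {\em ergodic}. An ergodic measure gives mass $0$ or $1$ to each measurable union of leaves. We write $\Gr(L)$ for the set of $k$-planes tangent to $L$.

The next two results are variable curvature counterparts of theorems of Mozes--Shah \cite{MS} and Ratner \cite{Ra}.

\begin{proposition}[No concentration]
\label{proposition:noconc}
Let $L$ be a closed totally geodesic submanifold of $M$. Let $N_i$ be closed totally geodesic submanifolds of dimension $k\geq2$, none contained in $L$. Then every weak limit of the $\mu_{N_i}$ gives mass zero to $\Gr(L)$.
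\end{proposition}

\begin{theorem}[Measure rigidity]
\label{theorem:measure}
Let $k>n/2$. Every ergodic invariant measure on $Z$ is carried by $\Gr(L)$ for some closed totally geodesic submanifold $L$ such that either $\dim L=k$ or $L$ is locally symmetric.
\end{theorem}

We prove Proposition \ref{proposition:noconc} in \S\ref{section:noconc}. In \S\ref{section:formal} we show that the support of an ergodic measure, unless it is one compact leaf, generates its own symmetries. Wronskians of infinitesimal deformations of a leaf are Killing fields on that leaf, and the nearby leaves fill out a symmetric space to infinite order. In \S\ref{section:main} we show that agreement to infinite order is enough to run Ratner's drift argument, and deduce Theorems \ref{theorem:measure} and \ref{theorem:main}. Theorem \ref{theorem:example} is proved in \S\ref{section:examples}. For earlier work on invariant submanifolds of geodesic flows in variable curvature, see Zeghib \cite{Ze}.

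\section{Proof of Proposition \ref{proposition:noconc}}
\label{section:noconc}

Scale the metric so that the curvature is at most $-1$. The lifts of $L$ form a locally finite family. Let $D$ bound the number of them that pass within distance $1$ of any point. Given $T>0$, choose $\epsilon>0$ with the following property: if a subspace $P$ has a tangent plane $T_pP$ within $\epsilon$ of $\Gr(\widetilde L)$ for a lift $\widetilde L$, then the $T$-ball about $p$ in $P$ lies within distance $1$ of $\widetilde L$. Let $U$ be the open $\epsilon$-neighborhood of $\Gr(L)$. It suffices to prove that
\begin{equation}
\label{eq:noconc}
\mu_N(U)\leq De^{-T}
\end{equation}
for every closed totally geodesic $k$-manifold $N=\Stab(P)\backslash P$ not contained in $L$.

Fix a lift $\widetilde L$ and put $\Lambda=\Stab(P)\cap\Stab(\widetilde L)$. The axis of any nontrivial element of $\Lambda$ lies in $P\cap\widetilde L$. So $\Lambda$ preserves a proper subspace $Q$ of $P$: take $Q=P\cap\widetilde L$ if this is nonempty, and any point otherwise. Let $\rho$ be the distance to $Q$ in $P$. By comparison, $\Delta\rho\geq(k-1)\tanh\rho$ off $Q$. Since $k\geq2$, the smooth $\Lambda$-invariant function $\phi=\log\cosh\rho$ satisfies
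$$|\nabla\phi|\leq1,\qquad \Delta\phi\geq\cosh^{-2}\rho+\tanh^2\rho=1.$$
Its gradient flow at time $T$ thus moves points by at most $T$ and multiplies volumes by at least $e^T$.

Let $C\subset P$ be the set where $T_pP$ is within $\epsilon$ of $\Gr(\widetilde L)$, and let $C'\subset P$ be the set of points within $1$ of $\widetilde L$. The flow takes $C$ into $C'$, so
$$\vol(\Lambda\backslash C)\leq e^{-T}\vol(\Lambda\backslash C').$$
Sum over the $\Stab(P)$-orbits of lifts $\widetilde L$. The left sides add up to at least $\mu_N(U)\vol(N)$, and the right sides to at most $De^{-T}\vol(N)$. This proves (\ref{eq:noconc}). \qed

\section{Infinitesimal hidden symmetries}
\label{section:formal}

In this section and the next, $n/2<k<n$, the measure $\mu$ is invariant and ergodic, and $Y\subset\Gr$ is its support. Note that $Y$ is a union of leaves. We work in $\widetilde M$ when convenient. Our convention is $R(u,w)=[\nabla_u,\nabla_w]-\nabla_{[u,w]}$.

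\subsection{Calculus on a closed set}

Say that a smooth function is {\em flat} at a point if it vanishes there with all its derivatives. For $z\in Y$, let $T_zY\subset T_z\Gr$ be the intersection of the kernels of $df_z$ over all smooth $f$ vanishing on $Y$. Smooth maps that agree on $Y$ have the same derivative on $T_zY$. Let $Y_0\subset Y$ be the set where $\dim T_zY$ is smallest.

\begin{lemma}[Differentiating on $Y$]
\label{lemma:flat}
The set $Y_0$ is open and dense in $Y$, is a union of leaves, and has full measure. Each point of $Y_0$ has a neighborhood in $Y$ that lies in a submanifold $S\subset\Gr$ with $T_zS=T_zY$ for all $z\in Y\cap S$. Every smooth function on $S$ that vanishes on $Y\cap S$ is flat at each point of $Y\cap S$.
\end{lemma}

\begin{proof}
At the given point, choose a maximal family of functions that vanish on $Y$ and have independent differentials. Near that point their common zero set is a submanifold $S$. We have $T_zY\subset T_zS$ on $Y\cap S$, with equality by minimality. So $Y_0$ is open in $Y$. If a function on $S$ vanishes on $Y\cap S$, then so do its first derivatives, and by induction so do all its derivatives.

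Consider the smooth vector fields on $\Gr$ whose value at each plane $z$ is the horizontal lift of a vector in $z$. Their flows preserve $Y$ and act transitively on each leaf. So $Y_0$ is a union of leaves. It has positive measure, hence full measure, hence is dense.
\end{proof}

Suppose that $\dim S=k$. Then one leaf contains an open subset of $Y$, and so carries $\mu$. An invariant measure on one leaf is a multiple of its volume. The leaf therefore has finite volume and injectivity radius bounded below, so it is compact, and Theorem \ref{theorem:measure} holds. {\em We assume from now on that $\dim S>k$.}

\subsection{Jacobi fields on a leaf}

Let $z\in Y_0$ be a plane at $x$, and let $P=\exp(z)$. The Levi-Civita connection identifies $T_z\Gr$ with $z\oplus\J_z$, where $z$ is the direction of the leaf and
$$\J_z=z^\perp\oplus\Hom(z,z^\perp).$$
Put $E_z=T_zY\cap\J_z$. These nonzero spaces form a continuous bundle over $Y_0$.

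\begin{lemma}
\label{lemma:fields}
There is a space $E$ of normal vector fields on $P$, each of them Jacobi along every geodesic of $P$, such that $X\mapsto(X(p),\nabla X(p))$ is an isomorphism $E\to E_{T_pP}$ for every $p\in P$.
\end{lemma}

\begin{proof}
For $\zeta\in\J_z$, let $X_\zeta$ be the normal part of the variation field of the submanifolds $\exp(z')$ as $z'$ moves in the direction $\zeta$. It is Jacobi along the geodesics through $x$. For $p\in P$ and $z'$ near $z$, let $\Pi_p(z')$ be the tangent plane of $\exp(z')$ at the point near $p$ where it crosses $\exp((T_pP)^\perp)$. The map $\Pi_p$ is smooth, takes $Y$ into $Y$, and has derivative
$$d\Pi_p(\zeta)=(X_\zeta(p),\nabla X_\zeta(p)).$$
Make the same construction near every tangent plane of $P$. On $Y$ we have $\Pi_q\circ\Pi_p=\Pi_q$. So for $\zeta\in E_z$, the field built from $d\Pi_p(\zeta)$ is again $X_\zeta$. Take $E=\{X_\zeta:\zeta\in E_z\}$.
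\end{proof}

Polarizing the Jacobi equation and using the Ricci and Bianchi identities gives $\nabla^2_{u,w}X=R(u,X)w$ for $X\in E$. Hence along a geodesic $\gamma$ of $P$ the pair $(X,A)=(X,\nabla X)$ solves
\begin{equation}
\label{eq:jacobi}
X'=A\dot\gamma,\qquad A'=R(\dot\gamma,X).
\end{equation}
Since $P$ is totally geodesic, this linear system makes sense on all of $\J$. For a unit vector $v\in z$, use it along the geodesic with velocity $v$ to split
$$\J_z=\J^s_v\oplus\J^0_v\oplus\J^u_v.$$
Here $\J^0_v=\{(0,A):Av=0\}$, and these solutions are parallel. The space $\J^s_v$ consists of the stable Jacobi fields $X$ normal to $P$, together with $A(t)=-\int_t^\infty R(\dot\gamma,X)$, computed in a parallel frame. Finally $\J^u_v=\J^s_{-v}$. By negative curvature this splitting is continuous in $(z,v)$, and $\J^s$ is uniformly exponentially contracted.

\begin{lemma}
\label{lemma:split}
For all $z\in Y_0$ and all unit $v\in z$, the space $E_z$ is the direct sum of its intersections $E^s_v,E^0_v,E^u_v$ with the three summands. These intersections vary continuously.
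\end{lemma}

\begin{proof}
This is a standard use of recurrence. Call a linear subspace of $\J_z$ {\em split} if it is the sum of its three intersections; this is a closed condition. Any subspace has a basis adapted to the flag $\J^s\subset\J^s\oplus\J^0\subset\J$, and it follows that its image under (\ref{eq:jacobi}) approaches the set of split subspaces as $t\to\infty$. So $E_z$ is split whenever $(z,v)$ is recurrent. Recurrent pairs are dense, because $\mu$ is invariant and has support $Y$. Thus $E_z$ is always split. The three dimensions are upper semicontinuous and have constant sum, so they are locally constant.
\end{proof}

Now define
$$V_z=\{X(x):X\in E\},\qquad \A_z=\{A:(0,A)\in E_z\},\qquad W_z=z\oplus V_z.$$
Thus $W_z$ is the image of $T_zY$ in $T_xM$. Put $r=\dim V_z$. The hypothesis $k>n/2$ is used only through the inequality $r<k$. The topological argument in the next proof is in the spirit of Szab\'o's \cite{Sz}.

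\begin{lemma}[Leaves turn in every direction]
\label{lemma:turn}
The number $r$ is positive and constant on $Y_0$, and $V$ is parallel along each leaf. For every nonzero $v\in z$ we have
\begin{equation}
\label{eq:onto}
\A_zv=V_z.
\end{equation}
\end{lemma}

\begin{proof}
The unit sphere of $z$ is connected, so $s=\dim E^s_v=\dim E^u_v$ does not depend on $v$. Nonzero stable Jacobi fields have no zeros. The values at $x$ of the fields in $E^s_v$ therefore form an $s$-plane $V^v$, and $V_z=V^v+V^{-v}$.

The orthogonal complements of $V^v\cap V^{-v}$ in $V_z$ form a vector bundle $\mathcal D$ of rank $2(r-s)$ over $\R P^{k-1}$. The difference of the orthogonal projections onto $V^v$ and $V^{-v}$ is a symmetric operator on $V_z$. It has kernel $V^v\cap V^{-v}$ and is odd in $v$. Hence $\mathcal D\cong\mathcal D\otimes\tau$, where $\tau$ is the tautological line bundle.

On the other hand, $\mathcal D$ is a subbundle of a trivial bundle of rank $r$. The Stiefel--Whitney classes satisfy $w(\mathcal D)w(\mathcal D^\perp)=1$ in $\mathbf F_2[t]/(t^k)$. The left side has degree at most $r<k$, so the identity holds in $\mathbf F_2[t]$, and $w(\mathcal D)=1$. The top class of $\mathcal D\otimes\tau$ is then $t^{2(r-s)}\neq0$. Since $\mathcal D\otimes\tau\cong\mathcal D$, this forces $r=s$.

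So $r$ is locally constant on $Y_0$, and it is constant by ergodicity. It is positive since $E\neq0$. In particular $V$ is a smooth bundle over $P$, and the fields in $E$ are sections of it.

The restrictions of these fields to the geodesic with velocity $v$ form a space of dimension $2r$. Those vanishing at $x$ form a subspace of dimension $r$. Each of them is determined by its derivative at $x$, which lies in $V_z$. This gives (\ref{eq:onto}). For such a field $X''(0)=0$ by the Jacobi equation. But the component of $X''(0)$ orthogonal to $V_z$ is twice the second fundamental form of the subbundle $V$, evaluated on $v$ and $X'(0)$. So this form vanishes, and $V$ is parallel.
\end{proof}

\subsection{Killing fields on a leaf}

\begin{proposition}[The leaves are symmetric]
\label{proposition:leaf}
The subspace $P$ is a symmetric space. Moreover,
\begin{equation}
\label{eq:parallel}
(\nabla_vR)(y,v)v=0\qquad\mbox{for all }v\in z,\ y\in W_z.
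\end{equation}
\end{proposition}

\begin{proof}
For $X_1,X_2\in E$, consider the Wronskian
$$\omega=\langle\nabla X_1,X_2\rangle-\langle X_1,\nabla X_2\rangle.$$
This $1$-form is constant on the velocity of each geodesic of $P$, so it is dual to a Killing field. Suppose that the $X_i$ vanish at $x$, with derivatives $A_i\in\A_z$. Then $\omega$ vanishes at $x$, and
$$(\nabla_v\omega)(w)=\langle A_1w,A_2v\rangle-\langle A_1v,A_2w\rangle.$$

We claim that these Killing fields move a given unit vector $v\in z$ in every direction. If not, there is a nonzero $w\perp v$ in $z$ for which the right side is always zero. By (\ref{eq:onto}), $A_1v=0$ then implies $A_1w=0$. So there is an endomorphism $\theta$ of $V_z$ with $Aw=\theta Av$ for all $A\in\A_z$, and $\theta$ is symmetric. An eigenvector of $\theta$ with eigenvalue $\lambda$ is orthogonal to $\A_z(w-\lambda v)$. This contradicts (\ref{eq:onto}) and proves the claim.

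The isotropy group of $P$ at each point is therefore transitive on unit vectors. So $P$ is two-point homogeneous, and hence symmetric (Wang and Tits; see \cite{Sz}). This gives (\ref{eq:parallel}) for $y\in z$.

Next let $A\in\A_z$ satisfy $Av=0$. On $Y$ we have the identity $R(w,v)v\in z$ for $v,w\in z$. Differentiating it in the direction $(0,A)\in T_zY$ gives
\begin{equation}
\label{eq:commute}
R(Aw,v)v=A\big(R(w,v)v\big).
\end{equation}
Extend $v,w,A$ by parallel transport along the geodesic with velocity $v$. By (\ref{eq:jacobi}), $A$ stays in $\A$, so (\ref{eq:commute}) holds along the whole geodesic. Its right side is parallel. This proves (\ref{eq:parallel}) for $y=Aw$.

It remains to see that, for fixed $v\neq0$, these vectors $Aw$ span $V_z$. Suppose that $y\in V_z$ is orthogonal to all of them. Then for each $w$ the functional $A\mapsto\langle y,Aw\rangle$ factors through $A\mapsto Av$. So there is a linear map $\psi:z\to V_z$ with
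$$\langle y,Aw\rangle=\langle\psi w,Av\rangle\qquad\mbox{for all }A\in\A_z,\ w\in z.$$
Since $r<k$, some $w\neq0$ has $\psi w=0$. Then $y$ is orthogonal to $\A_zw=V_z$, so $y=0$.
\end{proof}

\subsection{An osculating symmetric space}

Put $m=k+r$. Given a symmetric space $\X$ of noncompact type with base point $o$, and a linear isometric embedding $e:T_o\X\to T_xM$, let
$$\iota_e=\exp_x\circ\, e\circ\exp_o^{-1}:\X\to M.$$
Call $e$ {\em osculating} if $\iota_e^*g_M-g_\X$ and $\nabla d\iota_e$ are flat at $o$. In other words, $\iota_e$ is isometric and totally geodesic to infinite order at $o$.

\begin{proposition}[Symmetry to infinite order]
\label{proposition:formal}
Let $z\in Y_0$.
\begin{enumerate}
\item The restriction of the curvature $4$-tensor to $W_z$ is that of a rank one symmetric space $\X$. Every linear isometry $T_o\X\to W_z$ that matches the curvature tensors is osculating.
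\item For every $\ell$, and for $z'\in Y$ near $z$, the plane $W_{z'}$ lies within $O(d(z,z')^\ell)$ of a tangent plane of $\exp(W_z)$. The constant is locally uniform in $z\in Y_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $S$ as in Lemma \ref{lemma:flat}, and let $\pi:\Gr\to M$ be the projection. Choose coordinates $(a,b)\in\R^m\times\R^{n-m}$ centered at $x$, with $W_z=\ker db$. Then $a\circ\pi$ is a submersion on $S$ near $z$. Complete it to coordinates $(a,c)$ on $S$ centered at $z$, and write $b\circ\pi=\beta(a,c)$ on $S$. After replacing $b$ by $b-\beta(a,0)$, we may assume that $\beta(a,0)=0$. Let $L_z$ be the local submanifold $\{b=0\}$.

At points of $Y$ the map $\pi|_S$ has rank $m$, so $\partial_c\beta=0$ there. By Lemma \ref{lemma:flat}, $\partial_c\beta$ is flat at $z$. Hence $\beta$ is flat at $z$. Extend $W$ smoothly over $S$ by $W_{z'}=d\pi(\ker dc)$. This is the graph of $\partial_a\beta$, so $W_{z'}$ is a tangent plane of $L_z$ up to an error that is flat at $z$.

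Let $\mathcal T$ be the manifold of pairs $(z',v')$ with $z'\in S$ and $v'\in z'$. Fix a nonzero $v\in z$. By Lemma \ref{lemma:flat}, a function on $\mathcal T$ that vanishes over $Y$ is flat at $(z,v)$.

Extend $\beta$ to a function on $\Gr$ that is flat at $z$. The function $b\circ\pi-\beta$ vanishes on $Y$ near $z$. Differentiate it along the flow that transports $(z',v')$ along the geodesic with velocity $v'$. This flow preserves the set of pairs over $Y$, so the derivatives also vanish over $Y$. The derivatives of $\beta$ are flat at $(z,v)$. It follows that
$$b\circ\pi,\qquad db(v'),\qquad \Hess b\,(v',v')$$
are flat at $(z,v)$ as functions on $\mathcal T$.

By the first two of these, the map $(z',v')\mapsto v'\in TM$ agrees to infinite order with the map $\mathcal T\to TL_z$ given by the coordinates $(a,da(v'))$. By (\ref{eq:onto}), the latter map is a submersion at $(z,v)$. So $\Hess b\,(v',v')$ is flat at $v$ as a function on $TL_z$. Since it is polynomial in $v'$, its coefficients are flat at $x$. That is, the second fundamental form of $L_z$ is flat at $x$.

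Apply the same reasoning to $\langle(\nabla_{v'}R)(y,v')v',y\rangle$, where $y\in W_{z'}$ has fixed coordinates $da(y)$. This function vanishes over $Y$ by (\ref{eq:parallel}). A tensor with the symmetries of $\nabla R$ is determined linearly by such values, so the restriction of $\nabla R$ to $TL_z$ is flat at $x$. By the Gauss equation, the covariant derivative of the intrinsic curvature of $L_z$ is flat at $x$.

By the Ricci identity, the curvature tensor of $L_z$ at $x$ is annihilated by its own curvature operators. It is therefore the curvature tensor of a simply connected symmetric space $\X$ \cite[Ch.~IV]{He}, which has rank one because the curvature is negative. The Taylor series of a metric in normal coordinates is determined by the covariant derivatives of its curvature. So $L_z$ and $\X$ are isometric to infinite order. Also, the exponential maps of $L_z$ and $M$ agree on $W_z$ to infinite order. This proves (1).

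For (2), consider the squared distance from $W_{z'}$ to the manifold of tangent planes of $\exp(W_z)$. It is a smooth function of $(z,z')$ near the diagonal of $S\times S$. The argument above applies at each $z\in Y\cap S$ and shows that this function is flat in $z'$ at $z'=z$. Now use Taylor's theorem.
\end{proof}

\section{Proof of the main results}
\label{section:main}

\subsection{An approximate action}

The bundle $W$ is parallel along leaves, and $\nabla R$ vanishes on it. So the isomorphism type of $(W_z,z,R|_{W_z})$ is constant along leaves. By ergodicity and continuity it is constant on $Y_0$.

Fix a model for this type. It consists of a rank one symmetric space $\X=G/K$, with $G$ its full isometry group and $\f g=\f k\oplus\f p$, and a Lie triple system $\f q\subset\f p$ of dimension $k$. The Lie algebra $\f h=\f q+[\f q,\f q]$ is simple and noncompact, and its centralizer in $\f g$ lies in $\f k$. Let $H$ be the simply connected group with Lie algebra $\f h$.

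Let $F$ be the compact manifold of linear isometric embeddings $e:\f p\to T_xM$, $x\in M$. The group $K$ acts on $F$ on the right, and each $u\in\f p$ defines a flow $B_u$ on $F$. In this way each $\xi\in\f g$ defines a vector field $\xi^F$. We write $e*\xi$ for its time one flow.

Let $F_\infty\subset F$ be the closed, $K$-invariant set of osculating frames. Let $\widehat Y$ be the set of curvature preserving isometries $e:\f p\to W_z$ with $z\in Y_0$ and $e(\f q)=z$. Then $\widehat Y\subset F_\infty$ by Proposition \ref{proposition:formal}, and $\widehat Y$ is preserved by the flows of $\f h$ and of its centralizer.

\begin{lemma}
\label{lemma:action}
The following hold for every $\ell$.
\begin{enumerate}
\item $[\xi^F,\zeta^F]=[\xi,\zeta]^F$ at every point of $F_\infty$.
\item Uniformly for $e\in\widehat Y$, for $\xi$ in a bounded subset of $\f h$, and for small $\zeta\in\f g$,
$$d\big((e*\zeta)*\xi,\ (e*\xi)*(\Ad(\exp(-\xi))\zeta)\big)=O(|\zeta|^\ell).$$
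\item Uniformly for $e$ in a compact subset of $\widehat Y$, each $e'\in\widehat Y$ near $e$ lies within $O(d(e,e')^\ell)$ of a point $e*\zeta$ with $\zeta\in\f g$ small.
\end{enumerate}
\end{lemma}

\begin{proof}
For $e\in F$ define $j_e:G\to F$ by letting $j_e(g)$ be the isometric factor in the polar decomposition of $d\iota_e\circ dg_o$. If $e\in F_\infty$, then $j_e$ carries each left invariant field $\xi$ to $\xi^F$, to infinite order at the identity. This gives (1). It also shows that
\begin{equation}
\label{eq:compose}
(\cdots(e*\zeta_1)\cdots)*\zeta_p\quad\mbox{and}\quad j_e(\exp\zeta_1\cdots\exp\zeta_p)
\end{equation}
agree to infinite order at $\zeta_1=\dots=\zeta_p=0$. The resulting estimates are uniform on $F_\infty$, by Taylor's theorem and the compactness of $F$.

For (2), put $\sigma(t)=(e*t\xi)*(\Ad(\exp(-t\xi))\zeta)$. By (\ref{eq:compose}), $\sigma(t)$ agrees with $(e*\zeta)*t\xi$ to infinite order at $(t,\zeta)=0$. So $\sigma'(0)=\xi^F+O(|\zeta|^\ell)$. Applying this at the point $e*t\xi$ gives the same estimate for $\sigma'(t)$. Gronwall's inequality now gives (2).

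For (3), put $\delta=d(e,e')$. By Proposition \ref{proposition:formal}(2), $e'$ is within $O(\delta^\ell)$ of $d\iota_e\circ\phi$ for some linear isometry $\phi:\f p\to T_p\X$ with $d(o,p)=O(\delta)$. The map $e'$ preserves curvature, and $d\iota_e$ does so at $p$ up to $O(\delta^\ell)$. So $\phi$ preserves curvature up to $O(\delta^\ell)$. The stabilizer of the curvature tensor in $O(\f p)$ is $K$, and orbits of compact groups are embedded. Hence $\phi$ is within $O(\delta^\ell)$ of $dg_o$ for some $g\in G$, necessarily within $O(\delta)$ of the identity. Now apply (\ref{eq:compose}).
\end{proof}

If the flows of a subalgebra of $\f g$ preserve a closed subset of $F_\infty$, then they define a right action of the corresponding simply connected group on that subset. Indeed, the orbits of a family of flows are immersed submanifolds. On each orbit the map $\xi\mapsto\xi^F$ is a homomorphism by (1), and it integrates because the fields are complete. In particular $H$ acts on $\widehat Y$.

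We next lift $\mu$. Over $Y_0$, the isometries $\f p\oplus\R^{n-m}\to T_xM$ taking $\f q$ to $z$ form a principal bundle with group $O(k)\times O(n-k)$. The Haar lift of $\mu$ to this bundle is preserved by the flows $B_u$, $u\in\f q$. The frames whose restriction to $\f p$ lies in $\widehat Y$ form a subbundle, and its translates by the structure group partition the bundle into flow invariant sets. So almost every conditional measure is invariant under these flows. The structure group permutes the flows, and it permutes the conditional measures transitively. Hence all the conditional measures are invariant.

This gives an $H$-invariant probability measure on $\widehat Y$ that projects to $\mu$. Its ergodic components project to invariant measures on $Z$, and $\mu$ is an extreme point. So there is an $H$-ergodic probability measure $\nu$ on $\widehat Y$ that projects to $\mu$. Define
$$\f l=\Big\{\xi\in\f g:\int\xi^Ff\,d\nu=0\mbox{ for all }f\in C^\infty(F)\Big\}.$$
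These are exactly the $\xi$ whose flows preserve $\nu$. By Lemma \ref{lemma:action}(1), $\f l$ is a subalgebra, and it contains $\f h$. Its simply connected group $\mathcal L$ acts on the support of $\nu$.

\subsection{Additional invariance}

The next proof follows Ratner's argument \cite{Ra} in the form given by Einsiedler \cite{Ei}. The new point is the estimate (\ref{eq:shadow}), which takes the place of an action of $G$.

\begin{proposition}
\label{proposition:orbit}
The measure $\nu$ is carried by a single orbit of $\mathcal L$.
\end{proposition}

\begin{proof}
Suppose not. By ergodicity every orbit is then null. Split $\f g=\f l\oplus\f c\oplus\f r$ as an $\f h$-module, where $\f c$ is trivial and $\f r$ has no nonzero invariant vector. We will find a nonzero element of $\f l$ in $\f c$ or in $\f r$.

\medskip\noindent
{\em Step 1: nearby generic points.} Choose a copy of $\f{sl}_2(\R)$ in $\f h$ and a nonzero nilpotent element $\eta$ of it. Put $u_t=\exp(t\eta)$. By the Mautner phenomenon \cite{Mo}, $u_t$ is ergodic for $\nu$. By Egorov's theorem there is a set $\mathcal E$ of measure more than $0.9$ on which
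$$\frac1T\int_0^Tf(eu_t)\,dt\longrightarrow\int f\,d\nu$$
uniformly, for each continuous $f$.

Let $B\subset H$ be the exponential of a small ball. There is a compact set $\mathcal E_1\subset\widehat Y$ of positive measure such that, for each $e\in\mathcal E_1$, we have $eh\in\mathcal E$ for more than two thirds of all $h\in B$. By continuity of translation in $L^1(\nu)$, there are a small ball $B'\subset\f l$ and a set $\mathcal E_2$ of positive measure in the support of $\nu$ such that, for each $e\in\mathcal E_2$, we have $e*\zeta\in\mathcal E_1$ for more than two thirds of all $\zeta\in B'$.

Fix a Riemannian metric on $F$, with exponential map $\Exp$, and let $\mathcal C$ be the orthogonal complement of $\f g^F$ in $TF$. For $e\in F$ let
$$\Sigma_e=\{\Exp(y)*c\ :\ \rho\in\f r,\ y\in\mathcal C_{e*\rho},\ c\in\f c,\mbox{ all small}\}.$$
This is a submanifold through $e$, complementary to $\f l^F$, and it depends smoothly on $e$.

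Since orbits are null, there are points $a_j,a_j'\in\mathcal E_2$ in different orbits with $d(a_j,a_j')\to0$. The condition $a_j'*\zeta'\in\Sigma_{a_j*\zeta}$ defines a map $\zeta\mapsto\zeta'$ on $B'$, which tends to the identity in $C^1$ as $j\to\infty$. So for large $j$ we can arrange that both $a_j*\zeta$ and $a_j'*\zeta'$ lie in $\mathcal E_1$. We obtain distinct points $e_j,e_j'\in\mathcal E_1$ with $e_j'\in\Sigma_{e_j}$ and $d(e_j,e_j')\to0$.

Let $(\rho_j,y_j,c_j)$ be the coordinates of $e_j'$ in $\Sigma_{e_j}$. Put $e_j''=\Exp(y_j)=e_j'*(-c_j)$, which lies in $\widehat Y$. Lemma \ref{lemma:action}(3) gives $|y_j|=O((|\rho_j|+|y_j|)^\ell)$. Therefore, for large $j$,
\begin{equation}
\label{eq:start}
d(e_j'',e_j*\rho_j)=O(|\rho_j|^\ell)\qquad\mbox{for every }\ell.
\end{equation}

Suppose that $\rho_j=0$ for infinitely many $j$. Then $e_j'=e_j*c_j$ with $c_j\neq0$. The element $\exp c_j\in K$ commutes with $H$, and it carries a point $e_jh\in\mathcal E$ to a point $e_j'h\in\mathcal E$. So it preserves $\nu$. The stabilizer of $\nu$ in $K$ is closed and $c_j\to0$, so any limit of $c_j/|c_j|$ lies in $\f l\cap\f c$. This is a contradiction. We may thus assume that $\delta_j=|\rho_j|$ is positive.

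\medskip\noindent
{\em Step 2: the drift.} For each unit vector $\rho\in\f r$, the analytic function $h\mapsto[\eta,\Ad(h^{-1})\rho]$ is not identically zero, because the conjugates of $\eta$ span $\f h$. By compactness there is $\kappa>0$, independent of $\rho$, such that this function has norm at least $\kappa$ on more than two thirds of $B$. So we can choose $h_j\in B$ with
$$e_jh_j\in\mathcal E,\qquad e_j'h_j\in\mathcal E,\qquad |[\eta,\Ad(h_j^{-1})\rho_j]|\geq\kappa\delta_j.$$

Fix a small $\epsilon>0$, and take $j$ so large that $\delta_j$ is much smaller than $\epsilon$. Constants below depend on neither $j$ nor $\epsilon$. The function
$$p_j(t)=\Ad(h_ju_t)^{-1}\rho_j$$
is an $\f r$-valued polynomial of bounded degree, whose linear coefficient has norm at least $\kappa\delta_j$. Let $T_j$ be the first positive time at which $|p_j|=\epsilon$. Then $T_j\to\infty$ and $T_j\leq C\epsilon/\delta_j$. We claim that
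\begin{equation}
\label{eq:shadow}
d\big(e_j''h_ju_t,\ (e_jh_ju_t)*p_j(t)\big)\leq C\epsilon^2\qquad\mbox{for }0\leq t\leq T_j.
\end{equation}

To prove this we travel to $u_t$ along a geodesic. The Cartan decomposition in our copy of $\f{sl}_2(\R)$ gives $u_t=\exp(\xi_1)\exp(\alpha)\exp(\xi_2)$. Here $\xi_1,\xi_2$ are bounded, $\alpha$ lies in a fixed $\R$-diagonalizable line, and $|\alpha|\leq C\log(2+t)$. Put $I=\lceil\log(\epsilon/\delta_j)\rceil$, so that $|\alpha|\leq CI$. Cutting $\exp(\alpha)$ into $I$ equal steps writes $h_ju_t$ as a product of $I+3$ exponentials of bounded elements of $\f h$.

Follow $\rho_j$ through these steps under the adjoint action. For a suitable norm, $s\mapsto|\Ad(\exp(-s\alpha))\rho|$ is log-convex for every $\rho$. Our vector has size at most $C\delta_j$ at the beginning of $\exp(\alpha)$, and at most $C\epsilon$ at its end. Hence, when $i$ steps remain, its size is at most $C\epsilon e^{-i}$.

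Let $\Lambda$ be a common Lipschitz constant for the steps, as diffeomorphisms of $F$, and choose $\ell\geq2$ with $e^\ell\geq2\Lambda$. The initial error is bounded by (\ref{eq:start}), and the error made at each step is bounded by Lemma \ref{lemma:action}(2). The total error at the end is at most
$$C\sum_{i\geq0}\Lambda^i(\epsilon e^{-i})^\ell\leq2C\epsilon^2.$$
This proves (\ref{eq:shadow}).

\medskip\noindent
{\em Step 3: a new vector field.} Pass to a subsequence along which the polynomials $\epsilon^{-1}p_j(sT_j)$ converge on $[0,1]$. Let $\xi_\epsilon\in\f r$ be the value of the limit at $s=1$; it is a unit vector. For $f\in C^\infty(F)$, (\ref{eq:shadow}) gives
$$f(e_j''h_ju_t)-f(e_jh_ju_t)=(p_j(t)^Ff)(e_jh_ju_t)+O(\epsilon^2).$$
Average this over $(1-\sigma)T_j\leq t\leq T_j$. Let $j\to\infty$, and then let $\sigma\to0$. The left side tends to zero, since $e_jh_j$ and $e_j'h_j$ lie in $\mathcal E$ and $e_j''h_ju_t=(e_j'h_ju_t)*(-c_j)$ with $c_j\to0$. We get $\int\xi_\epsilon^Ff\,d\nu=O(\epsilon)$. So any limit of $\xi_\epsilon$ as $\epsilon\to0$ is a unit vector in $\f l\cap\f r$. This is a contradiction.
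\end{proof}

\subsection{Proof of Theorem \ref{theorem:measure}}

Let $\mathcal O$ be the orbit that carries $\nu$. It has finite invariant volume. Since $F$ is compact, there is a fixed neighborhood of the identity in $\mathcal L$ on which all orbit maps are injective. So $\mathcal O$ is a compact submanifold of $F$, contained in $F_\infty$.

The map $e\mapsto e(\f q)$ takes $\mathcal O$ onto $Y$ and has constant rank. Thus $Y$ is a finite union of compact sets, each lying in an embedded piece of the image. One of them has interior in $Y$, and so contains a neighborhood in $Y$ of some $z\in Y_0$. At this point $T_zY$ is the image of $\f l^F$. Its projection $W_z$ has dimension $m=\dim\f p$. Therefore
$$\f l+\f k=\f g.$$

It follows that the derivative of the action map $\mathcal O\times K\to F$ has image exactly $\f g^F$ at every point. Each field $\xi^F$ lifts to $\mathcal O\times K$, so its flow preserves $\Omega=\mathcal OK$. By the constant rank theorem, the orbits of $\f g$ in $\Omega$ have open preimages in $\mathcal O\times K$. There are thus finitely many orbits, and each is compact. So $\Omega$ is a compact submanifold with tangent bundle $\f g^F$.

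The quotient $L=\Omega/K$ is a closed, connected $m$-manifold. It immerses in $M$ with tangent planes $e(\f p)$, $e\in\Omega$. It is totally geodesic because the flows $B_u$, $u\in\f p$, preserve $\Omega$. It is locally symmetric because $\Omega\subset F_\infty$. Finally, $Y\subset\Gr(L)$. \qed

\subsection{Proof of Theorem \ref{theorem:main}}

Let $N_i$ be distinct maximal closed totally geodesic submanifolds of dimension greater than $n/2$. After passing to a subsequence, they have a common dimension $k$, and the measures $\mu_{N_i}$ converge to an invariant measure $\mu_\infty$.

By maximality, a proper closed totally geodesic submanifold $L$ contains at most one $N_i$. So $\mu_\infty(\Gr(L))=0$ by Proposition \ref{proposition:noconc}. There are only countably many such $L$ of positive dimension, since a lift of $L$ is determined by the limit set of its finitely generated stabilizer. Hence some ergodic component of $\mu_\infty$ gives mass zero to $\Gr(L)$ for every proper $L$.

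For this component, the submanifold provided by Theorem \ref{theorem:measure} must be $M$ itself. So $M$ is locally symmetric. It is arithmetic by the theorems of \cite{BFMS1,BFMS2,Co,GS} recalled in the introduction. For the last assertion, a closed totally geodesic hypersurface is always maximal, and the only negatively curved symmetric spaces containing a totally geodesic hypersurface are the real hyperbolic spaces. \qed

\section{Examples}
\label{section:examples}

We now prove Theorem \ref{theorem:example}. We begin with a totally geodesic complex hyperbolic surface $L$ inside a larger complex hyperbolic manifold. We then change the metric so that $L$ is no longer totally geodesic, while each of its complex lines moves off $L$ and stays totally geodesic. This requires a particular connection on the normal bundle, which we install first.

\subsection{Changing the normal connection}

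Let $L$ be a closed complex hyperbolic surface, totally geodesic in a complex hyperbolic manifold with curvature in $[-4,-1]$. The normal exponential map pulls the ambient metric back to a metric $g_{loc}$ on the normal bundle $\mathcal N$ of $L$. In this section $r$ denotes the norm on $\mathcal N$, and $\Sigma$ its unit sphere bundle. For a metric connection $D$ on $\mathcal N$ and $\lambda\geq1$, put
$$g_{D,\lambda}=dr^2+\sinh^2r\,g_{sph}+\lambda^2\cosh^2r\,g_L.$$
Here $g_{sph}$ is the round metric on the fibers of $\Sigma$, and the $D$-horizontal spaces are orthogonal to the fibers. Connection metrics of negative curvature go back to Anderson \cite{An}. The interpolation below is in the spirit of Farrell and Jones \cite{FJ}.

\begin{lemma}
\label{lemma:connection}
Given $D$, for large $\lambda$ there is a negatively curved metric on $\mathcal N$ that equals $g_{D,\lambda}$ for $r\leq1$ and equals $g_{loc}$ outside a compact set.
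\end{lemma}

\begin{proof}
{\em The inner metric.} Write a decomposable bivector as $\sigma=\sigma_0+\sigma_1$, where $\sigma_0$ is its purely horizontal part. For the trivial connection, $g_{D,\lambda}$ is a warped product, and its curvature form on $\sigma$ is at most $-\kappa|\sigma_0|^2-|\sigma_1|^2$, where
$$\kappa=\tanh^2r+\lambda^{-2}\cosh^{-2}r\geq\max(\tanh^2r,\lambda^{-2}).$$
For general $D$, use the radial gauge on a unit ball of $(L,\lambda^2g_L)$. The connection form is then $O(\lambda^{-2})$ in $C^3$. So $g_{D,\lambda}$ differs from the warped product by $O(\lambda^{-2})$ in $C^3$, uniformly in $r$ because $\sinh r\leq\cosh r$. The zero section is totally geodesic for both metrics, so the purely horizontal curvatures agree at $r=0$. Over the center of the ball, the curvature form therefore changes by at most
$$C\lambda^{-2}\big(\tanh r\,|\sigma_0|^2+|\sigma_0||\sigma_1|+|\sigma_1|^2\big)\leq C'\lambda^{-1}\big(\kappa|\sigma_0|^2+|\sigma_1|^2\big).$$
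So $g_{D,\lambda}$ is negatively curved for large $\lambda$. Fix such a $\lambda$.

\medskip\noindent
{\em The two ends.} For large $r$ we have $g_{D,\lambda}=dr^2+e^{2r}h_r$, where the metrics $h_r$ on $\Sigma$ converge smoothly and exponentially fast. The Jacobi fields of $g_{loc}$ along normal geodesics grow like $\cosh r$, $\sinh r$ and $\frac12\sinh2r$. Hence
$$g_{loc}=dr^2+e^{2r}\big(q+O(e^{-2r})\big)+e^{4r}\big(1+O(e^{-2r})\big)\theta^2.$$
Here $\theta$ is a contact form on $\Sigma$, and $q$ is a Hermitian metric on $\ker\theta$. On $\ker\theta$ we have $d\theta=2\omega$, where $\omega$ is the K\"ahler form of $q$.

A metric $dr^2+e^{2r}h_r$ has curvature close to $-1$ when $r$ is large and $h_r$ varies slowly in a compact family. So we can pass, through negative curvature, from $g_{D,\lambda}$ to $dr^2+e^{2r}(q+\theta^2)$.

\medskip\noindent
{\em The transition.} Continue with
$$dr^2+e^{2r}q+e^{4r}\tau(r)^2\theta^2,\qquad\mbox{and put }\beta=2+(\log\tau)'.$$
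At first $\tau=e^{-r}$ and $\beta=1$. Fix a small $\eta>0$. Starting at a very large $r$, raise $\beta$ slowly to $2+\eta$. Hold it there until $\tau$ is close to $1$, and then lower it slowly to $2$, so that $\tau\equiv1$ from then on. We can arrange that $e^{-r}\leq\tau\leq1$, that $|\beta'|\leq\eta$, and that at every $r$ either $\tau\leq\eta$ or $|\beta-2|\leq\eta$.

Rescale a local unitary frame of $\ker\theta$, and the vector field dual to $\theta$, to get an orthonormal frame $\partial_r,X_i,U$. Up to errors that are $O(e^{-r})$ in $C^1$, its nonzero brackets are
$$[\partial_r,X_i]=-X_i,\qquad[\partial_r,U]=-\beta U,\qquad[X_i,X_j]=-2\tau\omega_{ij}U.$$
So the curvature is within $O(\eta+e^{-r})$ of that of a solvable Lie group with these brackets, where $\beta,\tau$ are constants and either $\tau=0$ or $\beta=2$.

If $\tau=0$, the curvature is at most $-1$, since $\beta\geq1$. If $\beta=2$, the curvature form on a decomposable bivector $\sigma$ is
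$$-|\sigma|^2-(1-\tau^2)|\sigma'|^2-3\big(s\pm\tau\omega(\sigma)\big)^2.$$
Here $s$ is the $\partial_r\wedge U$ component of $\sigma$, and $\sigma'$ is its component in the span of the $X_i\wedge U$. To check this formula, note that the curvature is quadratic in $\tau$. Its constant term is the case $\tau=0$. Its leading coefficient is the Heisenberg curvature $|\sigma'|^2-3\omega(\sigma)^2$. Its value at $\tau=1$ is complex hyperbolic.

Since $\tau\leq1$, the curvature is again at most $-1$. Our metric is thus negatively curved for small $\eta$. Finally, restore the $O(e^{-2r})$ terms of $g_{loc}$ with a cutoff function at large $r$.
\end{proof}

\subsection{A counterexample in high codimension}

Let $n=2d\geq12$. The unitary group of the form
$$-\sqrt2\,|z_0|^2+|z_1|^2+\dots+|z_d|^2$$
over the integers of $\mathbf Q(\sqrt2,i)$ is a cocompact arithmetic lattice. Let $\Gamma_0$ be a torsion-free congruence subgroup. Let $\Gamma_L\subset\Gamma_0$ be the stabilizer of $\CH^2=\{z_3=\dots=z_d=0\}$, and put $L=\Gamma_L\backslash\CH^2$. The complex lines of $\CH^2$ defined over $\mathbf Q(\sqrt2,i)$ have cocompact stabilizers, and they are dense among all complex lines.

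Let $\mathcal V$ be the bundle of traceless Hermitian forms on $TL$, regarded as real quadratic forms. It has real rank $3$. Since $L$ has real dimension $4$ and $\mathcal N$ has real rank at least $8$, there is an orthogonal splitting $\mathcal N\cong\mathcal V\oplus\mathcal V'$. Let $D$ be the sum of the Levi-Civita connection on $\mathcal V$ and any metric connection on $\mathcal V'$. Let $g$ be the metric on $\mathcal N$ given by Lemma \ref{lemma:connection}.

The subgroup $\Gamma_L$ is defined by the vanishing of matrix entries, so it is closed in the congruence topology. Hence $L$ lifts to finite covers of $\Gamma_0\backslash\CH^d$ in which it has arbitrarily wide embedded tubes. Choose such a cover $M$ whose tube contains the set where $g\neq g_{loc}$. Then $g$ extends to a negatively curved metric on $M$.

\heading{Moving the complex lines.}
Let $\pi:\mathcal N\to L$ be the projection. Let $\chi(r)$ be a cutoff function equal to $1$ for $r\leq1/4$ and to $0$ for $r\geq1/2$. At a point of $\mathcal N$ whose $\mathcal V$-component is the form $S$, put
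$$g_\epsilon=g+\epsilon\,\chi(r)\,\pi^*S.$$
For small $\epsilon>0$ this metric is negatively curved.

In the region $r<1$, multiplication by $-1$ on $\mathcal V'$ is an isometry. So the disc bundle $\{r<1/2\}$ in $\mathcal V$ is totally geodesic. Its universal cover $\mathcal Y\subset\widetilde M$ is a disc bundle over $\CH^2$, and $PU(2,1)$ acts on $\mathcal Y$ by isometries.

Let $P\subset\CH^2$ be a complex line. Let $S_P$ be the unit section of $\mathcal V$ over $P$ that is a positive multiple of $g_L|_{TP}-g_L|_{TP^\perp}$. It is parallel along $P$. The circle group of complex reflections in $P$ has fixed set $\{tS_P:|t|<1/2\}$ in $\mathcal Y$. This set is therefore totally geodesic. For $|t|<1/4$ its metric is the warped product
$$dt^2+(\lambda^2\cosh^2t+c\,\epsilon t)\,g_P,$$
where $c>0$ is a constant. The warping function has a critical point $t_\epsilon\neq0$ near zero. So the slice $P_\epsilon=t_\epsilon S_P$ is a two-dimensional subspace of $\widetilde M$. For a dense set of lines $P$ it covers a closed totally geodesic surface in $M$. As $P$ varies, the surfaces $P_\epsilon$ foliate the sphere bundle of radius $|t_\epsilon|$ in $\mathcal Y$.

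\heading{Maximality.}
Let $\gamma$ be a radial geodesic in a fiber of $\mathcal V$. In Fermi coordinates $(t,y)$ near the point of $\gamma$ where $r=3/4$, add to the metric a small term $b_t(y,y)\,dt^2$, cut off away from that point. This changes neither $\mathcal Y$, nor $\gamma$, nor parallel transport along $\gamma$. It changes the Jacobi operator along $\gamma$ by $-b_t$.

A generic pair of symmetric matrices has no common invariant subspace other than zero and the whole space. Choose $b_t$ so that the Jacobi operators on $\dot\gamma^\perp$ at two different times form such a pair in a parallel frame. For the resulting negatively curved metric, the only subspaces of $\widetilde M$ containing a lift of $\gamma$ are that lift and $\widetilde M$. The Jacobi operator along $\gamma$ is not parallel, so the metric is not locally symmetric.

Suppose that $M$ had only finitely many maximal closed totally geodesic submanifolds of dimension at least $2$. Their lifts form a locally finite family. For a dense set of $P$ the surface $P_\epsilon$ lies in one of these lifts, so by local finiteness every $P_\epsilon$ does. By Baire's theorem, one lift $Q$ contains $P_\epsilon$ for an open set of lines $P$. Then $Q$ contains an open subset of the sphere bundle of radius $|t_\epsilon|$.

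Each fiber of $\mathcal Y$ is a ball in real hyperbolic $3$-space. It is totally geodesic, being the fixed set of a point reflection of $\CH^2$. A subspace that contains an open piece of a round sphere in such a fiber contains the whole fiber. So $Q$ contains an open subset of $\mathcal Y$, and hence all of $\mathcal Y$. In particular $Q$ contains a lift of $\gamma$, so $Q=\widetilde M$. This contradiction proves Theorem \ref{theorem:example}. \qed

\bigskip
The closed surfaces in this example are themselves arithmetic, even though the locally symmetric manifold that contained them has been destroyed. This suggests a replacement for the conjecture of \cite{FFL}.

\begin{conjecture}[Arithmetic submanifolds]
In a closed, negatively curved Riemannian manifold, all but finitely many closed totally geodesic submanifolds of dimension at least $2$ are locally symmetric and arithmetic.
\end{conjecture}

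\end{document}
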